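\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\op}[1]{\operatorname{#1}}
\newcommand{\Hom}{\op{Hom}}
\newcommand{\rdim}{\op{rdim}}
\newcommand{\tr}{\op{tr}}
\newcommand{\Sdim}{\op{\overline{Sdim}}}
\newcommand{\Db}{\op{D}^{\op{b}}}
\newcommand{\proj}{\mathsf{proj}}
\newcommand{\inj}{\mathsf{Inj}_{\op{coh}}}
\newcommand{\gen}{\mathrm{gen}}
\newcommand{\Se}{\mathbb S}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathcal T}
\newcommand{\D}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\X}{\mathcal X}
\newcommand{\sC}{\mathsf C}
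\newcommand{\newterm}{\textsf}
\numberwithin{equation}{section}

\title[Rouquier dimension of factorizations]{The exact Rouquier dimension of categories of graded factorizations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\renewcommand{\labelenumi}{\emph{\alph{enumi})}}

\begin{abstract}
We prove that, over any field, the Rouquier dimension of the category of graded factorizations of a weighted homogeneous polynomial with an isolated critical point equals the integer part of its central charge. This replaces estimates of M.\ Ballard, D.\ Favero, and L.\ Katzarkov by an equality for every weight sequence. We also determine the Rouquier dimension of Morita products with Deligne--Mumford stacks and of residual categories of Fano complete intersections. The upper bounds come from an inequality conjectured by A.\ Elagin and V.\ Lunts, which we prove in all characteristics.
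\end{abstract}

\maketitle

\section{Introduction}

The Rouquier dimension of a triangulated category is the least number of cones needed to build all objects from a single one, with sums, shifts, and summands allowed freely \cite{Rou}. It is not additive under the Morita product $\circledast$ of dg-categories. For instance, the derived category of a Dynkin quiver has dimension zero, while products of such categories have arbitrarily large dimension.

M.\ Ballard, D.\ Favero, and L.\ Katzarkov studied this phenomenon through graded factorizations in \cite{BFK14}. Let $A_m$ be the path algebra of a quiver of type $A_m$ and let $\mathbf d=(d_0,\ldots,d_n)$, with $d_i\geq 2$, be a weight sequence. They proved
\begin{equation}\label{eq: BFK}
 n+1-2q(\mathbf d)\ \leq\ \rdim \Db\Big(\op{mod}\bigotimes_{i=0}^n A_{d_i-1}\Big)\ \leq\ h(\mathbf d)-1.
\end{equation}
Here $q(\mathbf d)$ is the least number of parts in a partition of $\mathbf d$ into sequences with $\sum 1/d_i\leq 1$, and $h(\mathbf d)$ is the least number of parts in a partition into ADE sequences. When the bounds meet, they deduce new cases of D.\ Orlov's conjecture that $\rdim\Db(\op{coh}\X)=\dim\X$ \cite{Orl09b}. Their main example is the product of two Fermat elliptic curves and the Fermat $K3$ surface.

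In this paper we find the exact value, for all weight sequences and for potentials that need not be of Fermat type. Let $k$ be a field. Let $S=k[x_1,\ldots,x_n]$ be positively graded by a finitely-generated Abelian group $A$ of rank one, and let $w\in(x_1,\ldots,x_n)^2$ be homogeneous. Write $\proj(S,A,w)$ for the dg-category of graded matrix factorizations. The \newterm{central charge} is
\[
 \hat c:=\sum_{i=1}^n\Big(1-\frac{2\deg x_i}{\deg w}\Big).
\]
Throughout, $\X$ is a connected, smooth, and proper Deligne--Mumford stack over $k$, assumed tame and projective if $\op{char}k>0$, and $\inj(\X)$ is the usual enhancement of $\Db(\op{coh}\X)$.

\begin{theorem}\label{thm: main}
If $S/(\partial_1w,\ldots,\partial_nw)$ is finite-dimensional, then
\[
 \rdim\,[\proj(S,A,w)]=\lfloor\hat c\rfloor .
\]
More generally, $\rdim\,[\inj(\X)\circledast\proj(S,A,w)]=\dim\X+\lfloor\hat c\rfloor$.
\end{theorem}

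The formula includes the boundary case $\hat c\in\Z$, where the dimension jumps. For Fermat potentials it also holds when the characteristic divides the exponents.

\begin{theorem}\label{thm: Fermat}
For every field and all integers $d_0,\ldots,d_n\geq2$,
\[
 \rdim \Db\Big(\op{mod}\bigotimes_{i=0}^n A_{d_i-1}\Big)=n+1-\Big\lceil\sum_{i=0}^n\frac2{d_i}\Big\rceil .
\]
\end{theorem}

For example, if $\mathbf d$ consists of nine copies of $6$, then \eqref{eq: BFK} places the dimension between $5$ and $8$. Its value is $6$.

The method also applies to some categories that are not fractional Calabi--Yau.

\begin{theorem}\label{thm: CI}
Let $k$ be algebraically closed of characteristic zero. Let $X\subset\mathbb P^{N-1}$ be a smooth Fano complete intersection of degrees $d_1\geq\cdots\geq d_c\geq2$ and index $i_X=N-\sum d_j$. Define $\mathcal R_X$ by $\Db(\op{coh}X)=\langle\mathcal R_X,\mathcal O,\ldots,\mathcal O(i_X-1)\rangle$. Then
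\[
 \rdim\mathcal R_X=\dim X-\lceil 2i_X/d_1\rceil .
\]
\end{theorem}

All the upper bounds follow from one statement about the upper Serre dimension, $\Sdim$.

\begin{theorem}\label{thm: Serre}
Let $\T\neq0$ be the category of perfect modules over a smooth and proper dg-algebra over an arbitrary field. Then $\rdim\T\leq\Sdim\T$.
\end{theorem}

A.\ Elagin and V.\ Lunts conjectured this under the assumption that the upper and lower Serre dimensions agree; it is the first inequality of \cite[Conjecture 1.1]{EL}. Orlov's conjecture for every $\X$ as above is a consequence, see Corollary~\ref{cor: Orlov}.

Let us situate these results. After \cite{BFK14}, the closest work is \cite{Ela}, where Elagin computes the Rouquier dimension of certain tensor powers of $A_m$. Known cases of Orlov's conjecture include curves \cite{Orl09b}, toric varieties \cite{FH,HHL}, and rational and many ruled surfaces \cite{KhP}. N.\ Olander proved a version allowing countably many generators \cite{Ola}. The Serre dimensions of $\mathcal R_X$ were found by A.\ Kuznetsov and A.\ Perry \cite{KP}, and we use their computation.

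Section~\ref{sec: background} collects background. Theorem~\ref{thm: Serre} is proved in Section~\ref{sec: upper} by iterating the d\'ecalage functor of Deligne and Berthelot--Ogus, in the form given in \cite{BMS}. Each iteration makes a ghost divisible by a further power of a parameter $t$, much as Adams filtration becomes divisibility in \cite{Pst}. These gains add up, while the cost of removing the auxiliary summands is independent of the number of iterations. The lower bound, in Section~\ref{sec: lower}, uses truncations of the Koszul factorization by charge. Lowering the cutoff by $1$ is eventually a ghost, and lowering it by $\hat c$ is never zero. Section~\ref{sec: applications} combines the two bounds.

We expect $\rdim\T=\lfloor c\rfloor$ for every smooth and proper fractional Calabi--Yau category of dimension $c$. We do not prove the lower bound in that generality. Section~\ref{subsec: CY} proves it in the presence of a suitable bounded t-structure.

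\section{Background}\label{sec: background}

We follow the notation of \cite{BFK14}. In particular, $[\sC]$ is the homotopy category of a dg-category $\sC$, and $\sC\circledast\mathsf D$ is the dg-category of perfect $\sC\otimes_k\mathsf D$-modules. A smooth and proper dg-category is understood to have a generator.

\subsection{Generation time}

Let $\langle G\rangle_r$ consist of the summands of objects obtained from finite sums of shifts of $G$ using $r$ cones. Then $\rdim\T$ is the least $r$ such that $\T=\langle G\rangle_r$ for some $G$. It is unchanged by idempotent completion. An exact functor $\T\to\T'$ is \newterm{dense} if every object of $\T'$ is a summand of an object in its image. In that case $\rdim\T'\leq\rdim\T$. A morphism $f$ is a \newterm{$G$ ghost} if $\Hom(G[i],f)=0$ for all $i$.

\begin{lemma}[Ghost Lemma]\label{lem: ghost}
Let $r\geq1$. If $\T=\langle G\rangle_{r-1}$, then every composition of $r$ $G$ ghosts vanishes. The converse holds if all the spaces $\bigoplus_i\Hom(E,F[i])$ are finite-dimensional.
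\end{lemma}

\begin{proof}
See \cite[Lemma 4.11]{Rou} and \cite[Lemma 2.17]{BFK12}.
\end{proof}

\subsection{Serre functors}

A Serre functor $\Se$ on $\T$ comes with traces $\tr:\Hom(E,\Se E)\to k$. For $\alpha:E\to F$ and $\beta:F\to\Se E$, the pairing $\tr(\beta\alpha)$ is perfect and
\begin{equation}\label{eq: cyclic}
 \tr(\beta\circ\alpha)=\tr(\Se\alpha\circ\beta).
\end{equation}
The following observation is used in the proofs of both bounds.

\begin{lemma}\label{lem: ladder}
Let $u_j:E_{j+1}\to E_j$ and $\gamma_j:E_j\to\Se E_{j+1}$, for $j\in\Z$, satisfy $\gamma_j\circ u_j=\Se u_{j+1}\circ\gamma_{j+1}$. Then $\tr(\Se u_j\circ\gamma_j)$ is independent of $j$.
\end{lemma}

\begin{proof}
By \eqref{eq: cyclic}, $\tr(\Se u_j\circ\gamma_j)=\tr(\gamma_j\circ u_j)=\tr(\Se u_{j+1}\circ\gamma_{j+1})$.
\end{proof}

\begin{definition}[\cite{EL}]
Let $\T$ be as in Theorem~\ref{thm: Serre}, with generator $G$. Its \newterm{upper Serre dimension} is
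\[
 \Sdim\T:=\limsup_{m\to\infty}\frac1m\max\{i\mid\Hom(G,\Se^{-m}G[i])\neq0\}.
\]
\end{definition}

Thus, given $\rho>\Sdim\T$ and objects $X,Y$, for all large $m$ we have
\begin{equation}\label{eq: Sdim}
 \Hom(X,\Se^{-m}Y[i])=0\quad\text{for }i>\rho m.
\end{equation}

\subsection{Factorizations}\label{subsec: fact}

We need to allow parameters of degree zero. Let $B$ be a smooth integral $k$-algebra and put $S=B[x_1,\ldots,x_n]$ and $\mathfrak m=(x_1,\ldots,x_n)$. Let $A$ be a finitely-generated Abelian group of rank one with a degree map $\deg:A\to\Z$. Grade $S$ so that $B\subset S_0$ and $x_i\in S_{a_i}$, with $\deg a_i>0$. Let $w\in S_d\cap\mathfrak m^2$, with $\deg d>0$. Set
\[
 c_i:=2\deg a_i/\deg d,\qquad \hat c:=\sum_i(1-c_i).
\]

A factorization $F$ is a pair of maps of graded modules $F_{-1}\to F_0\to F_{-1}(d)$ whose two compositions are $w$. We write $d_F$ for both maps. One has $(d)\cong[2]$. Factorizations with finitely-generated projective components form the dg-category $\proj(S,A,w)$, with idempotent completion $\overline{\proj}(S,A,w)$. The category $[\proj(S,A,w)]$ is equivalent to the absolute derived category of all finitely-generated factorizations. In the latter, morphisms out of a projective factorization are homotopy classes of closed maps \cite{BDFIK}.

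Write $w=\sum x_iw_i$ with $w_i\in\mathfrak m$ homogeneous. The \newterm{Koszul factorization} is
\[
 E=S\otimes\Lambda(\xi_1,\ldots,\xi_n),\qquad d_E=\sum_i\Big(x_i\frac{\partial}{\partial\xi_i}+w_i\,\xi_i\Big).
\]
It is quasi-isomorphic to $B=S/\mathfrak m$, see \cite{Dyc,BDFIK}, and
\begin{equation}\label{eq: homotopy}
 d_E\,\xi_i+\xi_i\,d_E=x_i .
\end{equation}
Since $d_E$ has entries in $\mathfrak m$, the object $E$ is nonzero. Let $\proj_0(S,A,w)\subset\overline{\proj}(S,A,w)$ be the thick subcategory generated by the twists $E(a)$, $a\in A$.

The next lemma is a graded form of Auslander duality.

\begin{lemma}\label{lem: duality}
If $B$ is a field, then $\proj_0(S,A,w)$ is proper over $B$, with Serre functor $\Se=(-\sum a_i)[n]$. Moreover $\Se^h\cong[h\hat c]$ for some $h>0$.
\end{lemma}

\begin{proof}
Let $F,F'$ be projective factorizations in this category. The complex of free $S$-modules $\mathcal H(F,F')=\bigoplus_a\Hom^\bullet(F,F'(a))$ has cohomology modules of finite length, by \eqref{eq: homotopy}. Since $(d)\cong[2]$, properness follows. The supertrace identifies the $S$-dual of $\mathcal H(F,F')$ with $\mathcal H(F',F)$. As $S$ has finite injective dimension, local duality gives natural isomorphisms
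\[
 H^n\mathcal H(F',F)\cong\op{Ext}^n_S(H^0\mathcal H(F,F'),S)\cong H^0\mathcal H(F,F')^*(\textstyle\sum a_i).
\]
This identifies the Serre functor. Since $A$ has rank one, a positive multiple of $\sum a_i$ is a multiple of $d$, which gives the last claim.
\end{proof}

\section{D\'ecalage and a conjecture of Elagin and Lunts}\label{sec: upper}

Let $\T=[\sC]$ be as in Theorem~\ref{thm: Serre}, with $\sC$ small. The Serre functor is given by a bimodule, so it is an automorphism of $\sC$ in the homotopy category of dg-categories \cite{Toe}. Taking $\sC$ cofibrant, we represent it by a quasi-equivalence $F:\sC\to\sC$. After replacing $\sC$ by the colimit of $\sC\xrightarrow{F}\sC\xrightarrow{F}\cdots$, we may assume that $F$ is an automorphism. We identify $\T$ with the category of perfect right $\sC$-modules, write $h_X$ for the module represented by $X$, and put $\Se M:=M\circ F^{-1}$ for every module $M$.

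\subsection{Kernels and lattices}

A \newterm{kernel} $K$ is a finite one-sided twisted complex of representable bimodules. It acts on modules by
\[
 \Phi_K(M)=\Big(\bigoplus_{\alpha=1}^L M(X_\alpha)\otimes_k h_{Y_\alpha}[n_\alpha],\ d+\delta\Big),
\]
where $\delta_{\beta\alpha}\in\sC(X_\beta,X_\alpha)\otimes\sC(Y_\alpha,Y_\beta)$ vanishes unless $\beta>\alpha$. Morphisms of kernels are matrices with entries in such tensor products, and they compute morphisms in the derived category of bimodules. A matrix has \newterm{height at most $s$} if the first tensor factors of its entries can be taken in degrees $<s$. Every matrix has finite height.

By smoothness, there are a kernel $K_0$ and morphisms in the derived category of bimodules
\begin{equation}\label{eq: smooth}
 \Delta\xrightarrow{\ \iota_0\ }K_0\xrightarrow{\ \pi_0\ }\Delta,\qquad\pi_0\iota_0=1,
\end{equation}
where $\Delta$ is the diagonal.

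Let $R$ be $k[t]$ or a polynomial ring over it, placed in cohomological degree zero. We give $R$ an extra $\Z$-grading, called weight, in which $t$ has weight one. Let $\D(R)$ be the derived category of weight-graded dg $\sC\otimes R$-modules.

\begin{definition}
An \newterm{$R$-lattice} is such a module $N$ on which $t$ is injective. Its weight shifts are the submodules $t^jN\subset N[t^{-1}]$, for $j\in\Z$. Its \newterm{generic fiber} $N_\gen$ is the weight zero part of $N[t^{-1}]$. We call $N$ \newterm{finite} if $H^*N(X)$ is finitely generated over $k[t]$ for every $X\in\sC$.
\end{definition}

Bar resolutions are lattices. Hence a functor on lattices that preserves quasi-isomorphisms descends to $\D(R)$. Let $\cP\subset\D(k[t])$ be the subcategory of finite objects. By properness and \eqref{eq: smooth}, it is the thick subcategory generated by the $t^jh_X[t]$, and the weight components and generic fiber of a finite lattice lie in $\T$.

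For $q\geq1$ and a $t$-torsion-free complex $M$, the d\'ecalage $\eta_qM\subset M[t^{-1}]$ is
\[
 (\eta_qM)^i=\{v\in t^{qi}M^i\mid dv\in t^{q(i+1)}M^{i+1}\}.
\]
Its cycles are $t^{qi}\ker d$ and its boundaries are $t^{qi}(M^i\cap t^{-q}\op{im}d)$. So multiplication by $t^{qi}$ gives
\begin{equation}\label{eq: eta}
 H^i(M)/\ker(t^q)\cong H^i(\eta_qM),
\end{equation}
as in \cite[Lemma 6.4]{BMS}.

If $N$ is a lattice, the Leibniz rule shows that an element of $\sC(X',X)$ of degree $<s$ maps $\eta_qN(X)$ into $t^{-qs}\eta_qN(X')$. Therefore, for a kernel $K$, there are integers $\nu_\alpha$ such that
\[
 P(N):=\bigoplus_\alpha t^{\nu_\alpha}\,\eta_qN(X_\alpha)\otimes h_{Y_\alpha}[n_\alpha]\ \subset\ \Phi_K(N)[t^{-1}]
\]
is a dg-submodule for every $N$. For instance, take $\nu_\alpha=-qs\alpha$ if $\delta$ has height at most $s$, with $s\geq1$. We call such a functor $P$ a \newterm{$q$-model} of $K$.

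\begin{lemma}\label{lem: models}
Let $P$ be a $q$-model of $K$.
\begin{enumerate}
\item $P$ descends to an additive endofunctor of $\D(R)$. One has $P(N)_\gen=\Phi_K(N_\gen)$ and $P(t^jN[i])\cong t^{j-qi}P(N)[i]$.
\item If $t^qH^*N(X)$ is finitely generated over $k[t]$ for all $X$, then $P(N)$ is finite.
\item Let $P'$ be a $q$-model of $K'$ and $u:K\to K'$ a morphism, not necessarily closed. There is an integer $C$, independent of $R$ and $N$, with $t^Cu(P(N))\subset P'(N)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Filtering $P(N)$ by $\alpha$ and using \eqref{eq: eta} shows that $P$ preserves quasi-isomorphisms. Together with properness, it also gives b). The formulas in a) follow from the definition. Part c) holds because $u$ has finite height.
\end{proof}

\subsection{Ghosts and d\'ecalage}

For $G\in\cP$, call a morphism of $\D(R)$ a $G$ ghost if its image in $\D(k[t])$ is a ghost for every $t^jG$.

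\begin{lemma}\label{lem: ghosts persist}
Let $G'\in\cP$.
\begin{enumerate}
\item There is $G\in\T$ such that $f\otimes k[t]$ is a $G'$ ghost for every $G$ ghost $f$ in $\T$.
\item Let $P$ be a $q$-model. There is $G\in\cP$ with the following property. For any $R$, if $0\to N'\to N''\to N\to0$ is an exact sequence of finite $R$-lattices whose connecting morphism is a $G$ ghost, then
\[
 0\to P(N')\to P(N'')\to P(N)\to0
\]
is exact and its connecting morphism is a $G'$ ghost.
\end{enumerate}
\end{lemma}

\begin{proof}
A covariant functor on a triangulated category is \newterm{coherent} if it is a cokernel of a map of representable functors. Coherent functors are closed under kernels, cokernels, and extensions \cite{Fre}. A coherent functor $\Theta$ is a quotient of some $\Hom(G,-)$. If the connecting morphism of a triangle $N'\to N''\to N$ is a $G$ ghost, then $\Theta(N''[i])\to\Theta(N[i])$ is surjective for all $i$.

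a) Consider the functors $\Theta_j(M)=\Hom(t^jG',M\otimes k[t])$ on $\T$. If $G'=h_X[t]$, then $\Theta_j$ is $\Hom(X,-)$ for $j\geq0$ and zero for $j<0$. A general $G'$ is built from weight shifts of such objects. So each $\Theta_j$ is coherent, $\Theta_j=0$ for $j\ll0$, and $\Theta_j\cong\Theta_{j+1}$ for $j\gg0$. Choose $G$ so that every $\Theta_j$ is a quotient of $\Hom(G,-)$.

b) We may take $R=k[t]$. By \eqref{eq: eta}, each weight component of $H^i\eta_qN(X)$ is the image of a map between two representable functors of $N\in\cP$, so it is coherent. Filtering by $\alpha$ and using properness, each weight component of $H^iP(N)(Y)$ is coherent. Hence $\Hom(G',P(-))$ is coherent. Choose $G$ so that this functor is a quotient of $\Hom(G,-)$, and add to $G$ the objects $h_{X_\alpha}[t]/t^q$.

The added objects ensure that $N''(X_\alpha)/t^q\to N(X_\alpha)/t^q$ is surjective on cohomology. Being a surjection of complexes, it is then surjective on cycles. Now $t^{-qi}(\eta_qM)^i$ is the preimage in $M^i$ of the cycles of $M/t^q$. Thus $\eta_qN''(X_\alpha)\to\eta_qN(X_\alpha)$ is surjective. Its kernel is $\eta_qN'(X_\alpha)$ because $N$ is torsion-free. This proves exactness.

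Finally, $\Hom(G',P(-))$ is surjective on $t^jN''[i]\to t^jN[i]$ for all $i$ and $j$. By Lemma~\ref{lem: models}~a), this says that the new connecting morphism is a $G'$ ghost.
\end{proof}

Since $P(N[-1])[1]\cong t^qP(N)$, part b) turns a ghost $N\to N'$ into a ghost $P(N)\to t^qP(N')$. So $r$ ghosts gain a factor $t^{qr}$. We next find a model for which passing the Serre functor costs less than this.

\begin{lemma}\label{lem: twist}
Let $r>\Sdim\T$ be an integer. There are a kernel $K$ with a $q$-model $P$, morphisms $\Delta\xrightarrow{\iota}K\xrightarrow{\pi}\Delta$ with $\pi\iota=1$, and a closed morphism of kernels $\sigma:\Phi_K\Se\to\Se\Phi_K$ such that
\begin{equation}\label{eq: gain}
 \sigma\big(t^{qr}P(\Se N)\big)\subset t\,\Se P(N)
\end{equation}
for all lattices $N$ and, in the derived category of bimodules,
\begin{equation}\label{eq: compatible}
 \sigma\circ\iota\Se=\Se\iota,\qquad\Se\pi\circ\sigma=\pi\Se .
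\end{equation}
\end{lemma}

\begin{proof}
Choose $\rho$ and $q$ with $\Sdim\T<\rho<r-1/q$, and put $b=qr-1$. Let $s\geq1$ bound the height of the matrix $\delta$ of $K_0$, and let $P_0$ be the $q$-model with $\nu_\alpha=-qs\alpha$. Conjugation gives kernels $K_j$ with $\Phi_{K_j}=\Se^{-j}\Phi_{K_0}\Se^j$, models $P_j=\Se^{-j}P_0\Se^j$, and morphisms $\iota_j,\pi_j$ as in \eqref{eq: smooth}.

The $(\beta,\alpha)$ entry of a morphism $K_m\to K_0$ lies in
\[
 \sC(X_\beta,F^{-m}X_\alpha)\otimes\sC(F^{-m}Y_\alpha,Y_\beta).
\]
By \eqref{eq: Sdim}, for large $m$ the first factor has no cohomology above degree $D=\lfloor\rho m\rfloor$. Replace it by its canonical truncation $\tau_{\leq D+s(L+\beta-\alpha)}$. Composition with $\delta$ on either side raises $\beta-\alpha$ by at least one and raises the degree of the first factor by less than $s$. So these truncations define a subcomplex of $\Hom^\bullet(K_m,K_0)$. Filtering by $\beta-\alpha$ shows that its inclusion is a quasi-isomorphism.

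It follows that $\iota_0\pi_m$ has a closed representative $u$ of height at most $D+2sL$. Then $u(P_mN)\subset t^{-q(D+3sL)}P_0N$. Since $b>q\rho$, we can fix a large $m$, invertible in $k$, with $u(t^{mb}P_mN)\subset P_0N$ for all $N$. Set
\[
 K=\bigoplus_{j=0}^{m-1}K_j,\qquad P=\bigoplus_{j=0}^{m-1}t^{jb}P_j,\qquad\iota=(\iota_j)_j,\qquad\pi=\frac1m\sum_j\pi_j .
\]
Then $\Se^{-1}\Phi_K\Se$ has kernel $\bigoplus_{j=1}^mK_j$, and $t^b\Se^{-1}P\Se=\bigoplus_{j=1}^mt^{jb}P_j$. Map this kernel to $K$ by the identity on $K_1,\ldots,K_{m-1}$ and by $u$ on $K_m$. Applying $\Se$ gives a morphism $\sigma$ satisfying \eqref{eq: gain}. The identities $u\iota_m=\iota_0$ and $\pi_0u=\pi_m$ give \eqref{eq: compatible}.
\end{proof}

Let $e$ be a closed endomorphism of $K$ representing $\iota\pi$. Then $e^2-e$ is null-homotopic, and by \eqref{eq: compatible} so is $\sigma\circ e\Se-\Se e\circ\sigma$. Apply Lemma~\ref{lem: models}~c) to $e$ and to the two homotopies. We obtain $C\geq1$ such that $z:=t^Ce$ has the following properties for every $R$.
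\begin{itemize}
\item[(P1)] It preserves $P(N)$. So $P$ defines a functor $\D(R)\to\D(R[z])$, where $z$ has weight $C$.
\item[(P2)] The element $z^2-t^Cz$ acts by zero on $P(N)$ in $\D(R)$.
\item[(P3)] The morphism $\sigma:t^{qr}P(\Se N)\to t\,\Se P(N)$ lifts to $\D(R[z])$.
\end{itemize}
For (P3), note that $\sigma$ commutes with $z$ in $\D(R)$. Any such morphism $M\to M'$ lifts, because an $R[z]$-module $M$ is the cone of $z\otimes1-1\otimes z$ on $M\otimes k[z]$.

\subsection{Proof of Theorem~\ref{thm: Serre}}

Let $r\geq0$ be an integer with $r>\Sdim\T$. We find $G\in\T$ such that every composition of $r$ $G$ ghosts vanishes. For $r=0$ this would say that all identity maps vanish, so $\Sdim\T\geq0$. Lemma~\ref{lem: ghost}, with $r=\lfloor\Sdim\T\rfloor+1$, then gives the theorem.

\smallskip
\noindent\emph{The choice of $G$.} Take $K,P,\sigma$, and $C$ as above. Let $P'$ be a $4C$-model of $K_0$, and let $v:\Phi_{K_0}\Se\to\Se\Phi_{K_0}$ be a closed morphism of kernels representing $\Se\iota_0\circ\pi_0\Se$. By Lemma~\ref{lem: models}~c), there is $\ell\geq1$ with
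\begin{equation}\label{eq: ell}
 v\big(t^\ell P'(\Se N)\big)\subset t\,\Se P'(N)
\end{equation}
for all $N$. Put $G_\ell=0$. For $j=\ell-1,\ldots,0$, obtain $G_j$ from $G_{j+1}$ and $P$ by Lemma~\ref{lem: ghosts persist}~b). Obtain $G$ from $G_0$ by Lemma~\ref{lem: ghosts persist}~a).

Suppose that $E^0\to\cdots\to E^r$ are $G$ ghosts with nonzero composition. By Serre duality, there is a morphism $E^r\to\Se E^0$ such that the total composition $E^0\to\Se E^0$ has nonzero trace. We derive a contradiction in three steps.

\smallskip
\noindent\emph{Step 1: iteration.} Let $R_j=k[t,z_1,\ldots,z_j]$, with each $z_i$ of weight $C$. The elements $e_i=z_i/t^C$ act on generic fibers. For $0\leq j\leq\ell$ we construct finite $R_j$-lattices and morphisms in $\D(R_j)$,
\[
 N_j^0\to N_j^1\to\cdots\to N_j^r\to t^j\,\Se N_j^0,
\]
with composition $\gamma_j$, such that:
\begin{itemize}
\item[(i)] the first $r$ morphisms are $G_j$ ghosts;
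\item[(ii)] for $i\leq j$, the element $z_i^2-t^Cz_i$ acts by zero on $N_j^0$ in the derived category over the subring of $R_j$ that omits $z_i$;
\item[(iii)] $g_j:=(\gamma_j)_\gen\circ e_1\cdots e_j$ has nonzero trace.
\end{itemize}

For $j=0$, take $N_0^i=E^i\otimes k[t]$. Suppose stage $j<\ell$ is given, with semi-free representatives. Put $N_{j+1}^i=t^{qi}P(N_j^i)$, with $z_{j+1}$ acting as $z$. Each ghost $f:N_j^{i-1}\to N_j^i$ is the connecting morphism of an exact sequence of finite lattices
\[
 0\to N_j^i[-1]\to N''\to N_j^{i-1}\to0 .
\]
By Lemma~\ref{lem: ghosts persist}~b) and (P1), $P$ takes it to an exact sequence of $R_{j+1}$-lattices. The new connecting morphism $P(N_j^{i-1})\to t^qP(N_j^i)$ is a $G_{j+1}$ ghost, with generic fiber $\Phi_K(f_\gen)$. After weight shifts, these are the first $r$ morphisms. The last is
\[
 t^{qr}P(N_j^r)\to t^{qr+j}P(\Se N_j^0)\xrightarrow{\ \sigma\ }t^{j+1}\Se P(N_j^0),
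\]
where we use (P3).

Property (ii) for $i=j+1$ is (P2). For $i\leq j$, apply the additive functor of (P1) over the subring omitting $z_i$. For (iii), naturality of $\iota$ and \eqref{eq: compatible} give
\[
 g_{j+1}=\sigma\circ\Phi_K(g_j)\circ\iota\pi=\Se\iota\circ g_j\circ\pi .
\]
By \eqref{eq: cyclic}, this has the same trace as $g_j$.

\smallskip
\noindent\emph{Step 2: removing the poles of all the $e_i$ at once.} Write $N=N_\ell^0$. Let $R'=k[t,y_1,\ldots,y_\ell]$, with each $y_i$ of weight zero. Let $M$ be the derived base change of $N$ along
\[
 R_\ell\to R',\qquad z_i\mapsto t^Cy_i .
\]
Concretely, $M$ is the Koszul complex of the operators $z_i-t^Cy_i$ on $N[y_1,\ldots,y_\ell]$. It is an $R'$-lattice, and each $H^*M(X)$ is finitely generated over $R'$. The ring map becomes an isomorphism after inverting $t$, so $M_\gen\cong N_\gen$, with $y_i$ acting as $e_i$. Hence
\[
 \gamma:=(\gamma_\ell\otimes1)\circ y_1\cdots y_\ell:\ M\to t^\ell\,\Se M
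\]
has generic fiber $g_\ell$.

Fix $i$, and let $M_i$ be the Koszul complex of the other $\ell-1$ operators. By (ii), $z_i^2-t^Cz_i$ annihilates $H^*M_i(X)$. So $t^{2C}(y_i^2-y_i)$ annihilates the kernel and cokernel of $z_i-t^Cy_i$ on this module. Since $H^*M(X)$ is an extension of the two,
\[
 t^{4C}(y_i^2-y_i)^2\,H^*M(X)=0\qquad\text{for every }i.
\]
The exponent $4C$ does not depend on $\ell$. The $R'$-module $t^{4C}H^*M(X)$ is finitely generated and is killed by a monic polynomial in each $y_i$, so it is finitely generated over $k[t]$. By Lemma~\ref{lem: models}~b), $Q:=P'(M)$ is finite. Using \eqref{eq: ell}, we get
\[
 \gamma':\ Q\xrightarrow{P'(\gamma)}t^\ell P'(\Se M)\xrightarrow{\ v\ }t\,\Se Q .
\]
Its generic fiber is $\Se\iota_0\circ g_\ell\circ\pi_0$, which has nonzero trace by \eqref{eq: cyclic}.

\smallskip
\noindent\emph{Step 3: the contradiction.} The weight components $Q_j$ lie in $\T$. The morphism $\gamma'$ gives maps $\gamma'_j:Q_j\to\Se Q_{j-1}$ that commute with the maps $t:Q_{j-1}\to Q_j$. By Lemma~\ref{lem: ladder}, $\tr(\Se t\circ\gamma'_j)$ is independent of $j$. Evaluating on a generator of $\T$ and using finiteness, we see that $Q_j=0$ for $j\ll0$ and $Q_j\cong Q_\gen$ for $j\gg0$. So this trace is both zero and equal to $\tr(\gamma'_\gen)\neq0$. \qed

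\section{Truncations of the Koszul factorization}\label{sec: lower}

We return to the setting of Section~\ref{subsec: fact}. The critical locus of $w$ is arbitrary in this section.

\begin{definition}
Let $F$ be a factorization. An element of $(F_j)_a$, for $j\in\{-1,0\}$ and $a\in A$, has \newterm{charge} $j+2\deg a/\deg d$. For $\lambda\in\frac1{\deg d}\Z$, let $F_{\geq\lambda}$ be the span of the elements of charge at least $\lambda$.
\end{definition}

Multiplication by $x_i$ raises charge by $c_i$, and $d_F$ raises it by $1$. So $F_{\geq\lambda}$ is a subfactorization. A morphism $F\to F'(a)[j]$, viewed as a map from $F$ to $F'$, raises charge by $j+2\deg a/\deg d$.

On the Koszul factorization $E$, the operator $\xi_i$ raises charge by $c_i-1$. The truncations $E_{\geq\lambda}$ are free over $B$, and they equal $E$ for $\lambda\ll0$. They lie in $[\proj_0(S,A,w)]$, since the charge filtration exhibits $E/E_{\geq\lambda}$ as a finite extension of shifts and twists of $B$.

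\begin{lemma}\label{lem: eventually ghost}
Let $G\in\proj(S,A,w)$. For all $\lambda\gg0$, the inclusion $E_{\geq\lambda}\to E_{\geq\lambda-1}$ is a $G$ ghost.
\end{lemma}

\begin{proof}
This is an Artin--Rees argument. Let $Z_\lambda$ be the $S$-module spanned by the closed maps $G\to E_{\geq\lambda}$ of either parity and any $A$-degree. Put $h=\deg d$. The Rees module $\widetilde E=\bigoplus_\lambda E_{\geq\lambda}u^{h\lambda}$ is finitely generated over the Noetherian ring
\[
 B[u^{-1},x_1u^{hc_1},\ldots,x_nu^{hc_n}].
\]
Hence so is the submodule $\bigoplus_\lambda Z_\lambda u^{h\lambda}$ of $\Hom_S(G,\widetilde E)$. Once $h\lambda$ exceeds the $u$-degrees of its generators, we have $Z_\lambda=\sum_ix_iZ_{\lambda-c_i}$.

Write a homogeneous $\phi\in Z_\lambda$ as $\sum x_i\phi_i$, with $\phi_i\in Z_{\lambda-c_i}$ homogeneous. By \eqref{eq: homotopy}, $\sum\xi_i\phi_i$ is a null-homotopy of $\phi$. It takes values in $E_{\geq\lambda-1}$.
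\end{proof}

\begin{lemma}\label{lem: never zero}
If $B$ is a field and $\hat c>0$, then the inclusion $E_{\geq\lambda+\hat c}\to E_{\geq\lambda}$ is nonzero in $[\proj_0(S,A,w)]$ for every $\lambda$.
\end{lemma}

\begin{proof}
Since $E\neq0$, there is a morphism $g:E\to\Se E$ with nonzero trace. As $E$ is projective, $g$ is represented by a closed map. By Lemma~\ref{lem: duality}, this map raises charge by $n-\sum c_i=\hat c$.

Put $E_j=E_{\geq\lambda+j\hat c}$, with inclusions $u_j:E_{j+1}\to E_j$. Then $g$ restricts to maps $\gamma_j:E_j\to\Se E_{j+1}$ satisfying the hypothesis of Lemma~\ref{lem: ladder}. Since $E_j=E$ for $j\ll0$, we get $\tr(\Se u_0\circ\gamma_0)=\tr g\neq0$. Thus $u_0\neq0$.
\end{proof}

\begin{proposition}\label{prop: lower}
Every thick subcategory of $[\overline{\proj}(S,A,w)]$ that contains $[\proj_0(S,A,w)]$ has Rouquier dimension at least $\dim B+\lfloor\hat c\rfloor$.
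\end{proposition}

\begin{proof}
Put $m=\dim B$ and $r=\max(0,\lfloor\hat c\rfloor)$. By Lemma~\ref{lem: ghost}, it suffices to find, for each $G\in\proj(S,A,w)$, a nonzero composition of $m+r$ $G$ ghosts in $[\proj_0(S,A,w)]$.

Let $F^j=E_{\geq\lambda+j}$ for $0\leq j\leq r$. If $r=0$, choose $\lambda$ with $F^0=E$. Otherwise use Lemma~\ref{lem: eventually ghost} to choose $\lambda$ so that the inclusions $F^r\to\cdots\to F^0$ are $G$ ghosts. Call their composition $u$.

Each $\Hom^\bullet(G,F^j)$ is a complex of flat $B$-modules. Its total cohomology $H_j$ is finitely generated over $B$, because the cohomology of $\Hom_S(G,F^j)$ is finitely generated over $S$ and killed by a power of $\mathfrak m$. Choose a closed point of $\op{Spec}B$ at which all the $H_j$ are locally free, and let $\kappa$ be its residue field. As $B$ has finite global dimension, for every $B$-module $L$ of finite length supported at this point we have
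\[
 \bigoplus_i\Hom(G,F^j\otimes_BL[i])\cong H_j\otimes_BL,
\]
naturally in $L$ and compatibly with the inclusions. Consequently each $F^{j+1}\otimes\kappa\to F^j\otimes\kappa$ is a $G$ ghost. Moreover, since $H_0\otimes_B-$ is exact on such modules, each class in $\op{Ext}^1_B(\kappa,\kappa)$ induces a $G$ ghost $F^0\otimes\kappa\to F^0\otimes\kappa[1]$.

A generator $\theta$ of $\op{Ext}^m_B(\kappa,\kappa)$ is a product of $m$ classes of degree one. So
\[
 u\otimes\theta:\ F^r\otimes\kappa\to F^0\otimes\kappa[m]
\]
is a composition of $m+r$ $G$ ghosts. Its derived restriction to the fiber over $\kappa$ is the tensor product of $u\otimes_B\kappa$ with $\theta\otimes^{\mathbf L}_B\kappa$. The second factor is nonzero, since it maps $\op{Tor}^B_m(\kappa,\kappa)$ isomorphically to $\op{Tor}^B_0(\kappa,\kappa)$. If $r=0$, the first factor is the identity of a nonzero object. If $r>0$, it is nonzero by Lemma~\ref{lem: never zero} over $\kappa$, because $r\leq\hat c$. Hence $u\otimes\theta\neq0$.
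\end{proof}

\section{Applications to generation time}\label{sec: applications}

\subsection{Isolated singularities and weighted Fermat hypersurfaces}

In this subsection $S=k[x_1,\ldots,x_n]$.

\begin{theorem}\label{thm: general}
If $\mathsf M=\proj_0(S,A,w)$ is smooth, then
\[
 \rdim\,[\inj(\X)\circledast\mathsf M]=\dim\X+\lfloor\hat c\rfloor .
\]
\end{theorem}

\begin{proof}
The category $\mathsf M$ has a generator because $A/\Z d$ is finite. The category $\inj(\X)$ is smooth and proper \cite{BLS}, with Serre functor $-\otimes\omega_\X[\dim\X]$ \cite{Nir}. So the Morita product is smooth and proper, and its Serre functor is the tensor product of those of the factors. Since $\X$ has finite cohomological dimension, Lemma~\ref{lem: duality} and the K\"unneth formula bound its upper Serre dimension by $\dim\X+\hat c$. Theorem~\ref{thm: Serre} gives the upper bound.

For the lower bound, choose an \'etale map $p:V=\op{Spec}B\to\X$ with $V$ integral. It is affine, and the diagonal of $V\times_\X V$ is open and closed. Hence the identity is a summand of $p^*p_*$ at the level of kernels, and this persists after tensoring with $\mathsf M$. So each object $N$ of $\inj(V)\circledast\mathsf M$ is a summand of $p^*p_*N$. Write $p_*N$ as a filtered homotopy colimit of perfect modules. Since $N$ is compact, it is a summand of the pullback of one of them. Thus
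\[
 p^*:[\inj(\X)\circledast\mathsf M]\to[\inj(V)\circledast\mathsf M]
\]
is dense. The target is $[\proj_0(B\otimes S,A,w)]$, as both are generated by the $B\otimes E(a)$ with the same morphism complexes. Now apply Proposition~\ref{prop: lower}.
\end{proof}

The following is well known in characteristic zero; compare \cite{Dyc}. We include an argument valid over any field.

\begin{lemma}\label{lem: smooth}
If $S/(\partial w)$ is finite-dimensional, then $\overline{\proj}(S,A,w)$ is smooth and equals $\proj_0(S,A,w)$.
\end{lemma}

\begin{proof}
Choose homogeneous bases, so that differentials and morphisms in $\proj(S,A,w)$ are matrices over $S$. Differentiate $d_F^2=w$ and the formula for the differential of a morphism. This shows that multiplication by $\partial_iw$ is the Hochschild coboundary of the cochain whose components are, up to sign, $\partial_id_F$ and $\phi\mapsto\partial_i\phi$. So it vanishes in the derived category of bimodules. Hence the diagonal is a summand of the bimodule given by tensoring with the Koszul complex on $\partial_1w,\ldots,\partial_nw$. That complex resolves $S/(\partial w)$, which has finite length. The diagonal therefore lies in the thick subcategory generated by the bimodules
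\[
 (F',F)\mapsto\Hom^\bullet(F',F\otimes_Sk(a)).
\]

Now $F\otimes_Sk(a)=\bigoplus_bW_b(F)\otimes_kk(b)$, where $b$ runs over representatives of $A/\Z d$ and $W_b(F)$ is a complex of vector spaces. So each of these bimodules is a finite sum of products $\Hom^\bullet(-,k(b))\otimes W_b$. If $E'$ is the Koszul factorization of $-w$, then $F\otimes_Sk$ is naturally quasi-isomorphic to $F\otimes_SE'=\Hom_S(E'^\vee,F)$. Thus each $W_b$ is quasi-representable, and the diagonal is perfect. Fixing $F$ in the same argument shows that the $k(b)$ generate.
\end{proof}

Theorem~\ref{thm: main} follows from Theorem~\ref{thm: general} and Lemma~\ref{lem: smooth}.

\begin{proof}[Proof of Theorem~\ref{thm: Fermat}]
Over any field, $\proj(k[x],\Z,x^d)$ is an enhancement of $\Db(\op{mod}A_{d-1})$ and is generated by the twists of $k$ \cite{Orl09a}. Let $B_{\mathbf d}=\Z^{n+1}/(d_i\mathbf e_i-d_j\mathbf e_j)$, as in \cite[Section 3.2]{BFK14}. The exterior product
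\[
 \bigotimes_{i=0}^n\proj(k[x_i],\Z,x_i^{d_i})\to\proj\Big(k[x_0,\ldots,x_n],B_{\mathbf d},\sum x_i^{d_i}\Big)
\]
is an isomorphism on morphism complexes, by the choice of grading. It takes products of twists of the Koszul factorizations to the twists of $E$. So $\proj_0$ of the right-hand side is an enhancement of $\Db(\op{mod}\bigotimes A_{d_i-1})$. It is smooth, since tensor products of smooth algebras are smooth. Apply Theorem~\ref{thm: general} with $\hat c=\sum(1-2/d_i)$.
\end{proof}

The weight sequence $(2)$ gives $\mathsf M=\op{perf}k$ and $\hat c=0$. Theorem~\ref{thm: general} then reads as follows.

\begin{corollary}\label{cor: Orlov}
One has $\rdim\Db(\op{coh}\X)=\dim\X$. In particular, in characteristic zero, Orlov's conjecture holds for all products of weighted Fermat hypersurfaces, with no condition on the weights.
\end{corollary}

\begin{example}
Let $k=\mathbb C$ and let $Q_1,\ldots,Q_s$ be Dynkin quivers with Coxeter numbers $h_1,\ldots,h_s$. By \cite{KST}, $\Db(\op{mod}kQ_i)$ is the category of graded factorizations of a simple singularity, of central charge $1-2/h_i$. The preceding proof gives
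\[
 \rdim\Db\Big(\op{mod}\bigotimes_{i=1}^skQ_i\Big)=s-\Big\lceil\sum_{i=1}^s\frac2{h_i}\Big\rceil .
\]
\end{example}

\subsection{Complete intersections}

\begin{proof}[Proof of Theorem~\ref{thm: CI}]
The category $\mathcal R_X$ is admissible in $\Db(\op{coh}X)$, so it is smooth and proper. Kuznetsov and Perry prove that $\Sdim\mathcal R_X=\dim X-2i_X/d_1$ \cite[Theorem 1.7]{KP}; their attainability hypothesis is automatic in characteristic zero. Theorem~\ref{thm: Serre} gives the upper bound.

Let $f_1,\ldots,f_c$ be the equations of $X$. Let $\mathbb G_m^2$ act on $U=\mathbb A^N\times(\mathbb A^c\setminus0)$, with the coordinates $x_i$ of weight $(1,0)$ and $p_j$ of weight $(-d_j,1)$. By \cite{Isi,Shi} and \cite[Section 7]{BFK19}, $\mathcal R_X$ is equivalent to the absolute derived category of coherent equivariant factorizations of $\sum p_jf_j$ on $U$.

Coherent factorizations extend from invariant open subsets, so restriction to $\{p_1\neq0\}$ is dense. Setting $p_1=1$ identifies the category on this chart with $[\proj(S,\Z,w)]$, where
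\[
 S=k[x_1,\ldots,x_N,p_2,\ldots,p_c],\qquad w=f_1+\sum_{j\geq2}p_jf_j,
\]
and $\deg x_i=1$, $\deg p_j=d_1-d_j$, $\deg w=d_1$. Let $B$ be the polynomial ring on the $p_j$ of degree zero. The remaining variables have positive degree, and
\[
 \dim B+\hat c=N\Big(1-\frac2{d_1}\Big)+\sum_{j\geq2}\Big(1-\frac{2(d_1-d_j)}{d_1}\Big)=\dim X-\frac{2i_X}{d_1}.
\]
Proposition~\ref{prop: lower} gives the lower bound.
\end{proof}

\subsection{Other Calabi--Yau categories}\label{subsec: CY}

Theorem~\ref{thm: main} suggests the following statement.

\begin{conjecture}\label{conj: CY}
Let $\T$ be as in Theorem~\ref{thm: Serre}. If $\Se^h\cong[hc]$ for some $h>0$, then $\rdim\T=\lfloor c\rfloor$.
\end{conjecture}

The inequality $\leq$ is Theorem~\ref{thm: Serre}. We finish with a criterion for the reverse inequality that does not involve factorizations.

\begin{proposition}
Let $\T$ be as in Theorem~\ref{thm: Serre}. If $\T$ has a bounded t-structure with $\Se(\T^{\leq0})\subset\T^{\leq-r}$, then $\rdim\T\geq r$. In particular, Conjecture~\ref{conj: CY} holds for every Calabi--Yau category with a bounded t-structure.
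\end{proposition}

\begin{proof}
Suppose $r\geq1$ and $\T=\langle G\rangle_{r-1}$. Let $\mathcal U$ consist of the finite sums of the objects $U=\tau_{\leq j}(G[i])$, for $0\leq j<r$ and $i\in\Z$. Then $\Se\,\mathcal U\subset\T^{\leq-1}$. Write $\mathcal U^{*s}$ for the class of $s$-fold extensions of objects of $\mathcal U$.

We claim that, for $0\leq s\leq r$, any morphism from $F\in\T^{\leq r-s}$ to an $s$-fold extension $Z$ of sums of shifts of $G$ factors through $\mathcal U^{*s}$. This is trivial for $s=0$. For $s>0$, take a triangle $Z'\to Z\to G_1$, with $G_1$ a sum of shifts of $G$ and $Z'$ an $(s-1)$-fold extension. Lift $F\to G_1$ to $\tau_{\leq r-s}G_1$, and let $F'\in\T^{\leq r-s+1}$ be the fiber of the lift. The map $F'\to Z$ lifts to $Z'$, so by induction it factors through some $Z''\in\mathcal U^{*(s-1)}$. Then $F\to Z$ factors through the homotopy pushout of $F\leftarrow F'\to Z''$, which lies in $\mathcal U^{*s}$. This proves the claim. Hence every object of $\T^{\leq0}$ is a summand of an object of $\mathcal U^{*r}$.

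Now take $Y_0\neq0$ in the heart. Given $Y_j\in\T^{\leq0}$, let $Y_{j+1}$ be the fiber of the coevaluation
\[
 Y_j\to\bigoplus_U\Hom(Y_j,\Se U)^*\otimes\Se U .
\]
The sum is finite by properness and boundedness. Its value lies in $\T^{\leq-1}$, so $Y_{j+1}\in\T^{\leq0}$ and $H^0Y_{j+1}\to H^0Y_j$ is surjective. Thus $Y_r\to Y_0$ is nonzero.

By Serre duality, the coevaluation is injective on each $\Hom(U,-)$. So $Y_{j+1}\to Y_j$ kills all morphisms from $\mathcal U$, and $Y_r\to Y_0$ kills all morphisms from $\mathcal U^{*r}$. Since $Y_r$ is a summand of an object of $\mathcal U^{*r}$, this is a contradiction.
\end{proof}

\end{document}
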